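# CORRELATIONS BELOW THE IMRY-MA BOUND IN RANDOM-FIELD HEISENBERG MODELS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rigorous inequalities are derived for $n$-component ferromagnets, $n\ge3$, on simple cubic lattices. The random field is Gaussian, of any nonzero variance $\Delta$, and dilute pinning centers of any strength may also be present. For isotropic spins, at every temperature, the mean-square magnetization of a cube of side $L$ is $o(1/L)$ in the infinite-volume limit. This is strictly below the Imry-Ma rate $1/L$. The nonlocal susceptibility obeys the sum rule $\sum_{\bf r}|{\bf r}|\chi({\bf r})^2\le C(J^2+\Delta)/\Delta^2$. A phase with power-law correlations must therefore have $\bar\eta>2$ and $\eta>1$. This excludes the $|{\bf k}|^{-3}$ structure factor proposed by Fisch for the isotropic model, and also the marginal $|{\bf k}|^{-2}$ form of a variational Bragg glass. With a cubic anisotropy $K$, the bounds hold up to lengths of order $(J/|K|)^{1/2}$.

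PACS numbers: 64.70.Pf, 75.10.Nr, 75.10.Hk, 75.50.Lk

## I. INTRODUCTION

Mixed molecular crystals often freeze into states with no long-range orientational order. The experiments are reviewed in Ref. 1 and the theories in Ref. 2. A long-standing question is how much order such a state can retain in three dimensions, and in particular whether it can have quasi-long-range order (QLRO), with correlations that decay as a power of the distance.

The usual model is a Heisenberg ferromagnet in a random field. We take
$$
H=H_0-G\sum_{i'}({\bf S}_{i'}\cdot{\bf n}_{i'}-1)-\sum_i{\bf h}_i\cdot{\bf S}_i ,\qquad
H_0=-J\sum_{\langle ij\rangle}{\bf S}_i\cdot{\bf S}_j-K\sum_{i,\alpha}(S_i^\alpha)^4 . \tag{1}
$$
The ${\bf S}_i$ are unit vectors with $n\ge3$ components, on a periodic cubic lattice of side $N$. Each site is independently a defect site $i'$ with probability $x$. The ${\bf n}_{i'}$ are independent uniform unit vectors, and $0\le G\le\infty$. The $h_i^\alpha$ are independent centered Gaussians of variance $\Delta>0$, which may be arbitrarily small. Without its last term, Eq. (1) is the Hamiltonian of Fisch [3].

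Fisch simulated a version in which the spins take twelve directions. He reported a QLRO phase with structure factor $S({\bf k})\sim|{\bf k}|^{-3}$, whose magnetization decays only logarithmically with size. Writing $S({\bf k})\sim|{\bf k}|^{-(4-\bar\eta)}$, this is $\bar\eta=1$. He gave indirect evidence that the phase survives for isotropic spins.

Larkin [4] and Imry and Ma [5] argued that a random field destroys ferromagnetism when $K=0$, and Aizenman and Wehr [6] proved it. The argument also suggests a rate. A region of size $L$ with magnetization $m_L$ gains an energy $m_LL^{3/2}$ from the field and can be twisted at a cost of order $L$, so one expects $m_L^2\lesssim1/L$. This energy balance can give nothing more. Indeed, the variational theory of the $n=2$ Bragg glass [7] has correlations which decay exactly as $1/r$.

For larger $n$, renormalization group calculations predict that there is no QLRO at all. Feldman [8] obtained this for $n>3$ near four dimensions, using the Schwartz-Soffer inequality [9], and later work [10] included $n=3$. To our knowledge it has been proved only for strong disorder [11]. For arbitrary disorder, the best published bounds we know are those of Dario, Harel and Peled [12]. In three dimensions they obtain $L^{-1/10}$ for the mean modulus of the block magnetization, uniformly in the boundary condition. They obtain $L^{-1/2}$ for the disorder average of the magnetization vector induced by a fixed boundary condition; that average does not control the structure factor. Their proofs use rotations in a single plane, and do not distinguish $n=2$ from $n\ge3$.

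We will find that for $n\ge3$ the Imry-Ma rate itself cannot be attained. Write $\mathsf E$ for the disorder average and $\langle\cdot\rangle$ for the thermal average at temperature $T>0$, and define
$$
\chi({\bf r})=T^{-1}\mathsf E\big[\langle S_0^1S_{\bf r}^1\rangle-\langle S_0^1\rangle\langle S_{\bf r}^1\rangle\big],\qquad
m_L^2=\mathsf E\Big\langle\Big|L^{-3}\sum_{i\in\Lambda_L}{\bf S}_i\Big|^2\Big\rangle ,
$$
where $\Lambda_L$ is a cube of side $L$. Let $L_0=\min\{N/200,\,(J/|K|)^{1/2}\}$, and assume $L_0\ge1$. Our results are
$$
\sum_{|{\bf r}|_\infty\le L_0}|{\bf r}|\,\chi({\bf r})^2\le C\,\frac{J^2+\Delta}{\Delta^2}, \tag{2}
$$
with an absolute constant $C$, and
$$
\sum_{L=1,2,4,8,\ldots;\ L\le L_0}\big(L\,m_L^2\big)^6\le C'\qquad(0<T\le T_0). \tag{3}
$$
Here $T_0$ is arbitrary, and $C'$ depends only on $n$, $\Delta/J^2$ and $T_0/J$. Neither constant depends on $N$, $K$, $G$ or $x$, and both bounds are uniform as $T\to0$. For $K=0$ and $N\to\infty$, Eq. (3) gives $Lm_L^2\to0$. We will not prove exponential decay, and we will not treat the twelve-state model.

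Twisting the disorder and exploiting concavity of the free energy is the method of Refs. 6 and 12. Our use of the Cauchy-Schwarz inequality is a form of the classical Bogoliubov inequality [13]. That non-Abelian fluctuations consume stiffness at every scale is Polyakov's idea [14], and non-commuting rotations are central to the recent proof of exponential decay in the pure two-dimensional model [15] (see also Ref. 16). Section III was also suggested by the commutator estimates of Maz'ya and Verbitsky [17]. No theorem from these works is assumed below.

## II. LOCAL ROTATIONS OF THE DISORDER

We set $J=1$, so that $|K|L_0^2\le1$, and write $\|V\|_p=(\mathsf E|V|^p)^{1/p}$. The constants $C,c>0$ may change from line to line. In Secs. II-IV they are absolute, except as shown by a subscript.

Let $\omega$ denote all of the disorder, and let $F(\omega)$ be the free energy. We absorb the $G$ term into a single-spin measure $\nu_i$, which is a point mass on a defect site if $G=\infty$. A family of rotations $g=(g_i)$ acts on $\omega$ by rotating ${\bf h}_i$ and ${\bf n}_i$, and $g\omega$ has the same law as $\omega$. Changing variables ${\bf S}_i\to g_i{\bf S}_i$ gives
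$$
F(g\omega)=-T\ln\int\exp\Big\{-\frac1T\Big[H_0(g{\bf S})-\sum_i{\bf h}_i\cdot{\bf S}_i\Big]\Big\}\prod_i\nu_i(d{\bf S}_i). \tag{4}
$$
For any smooth family of Hamiltonians,
$$
\partial_a\partial_bF=\langle\partial_a\partial_bH\rangle-P(\partial_aH,\partial_bH),\qquad
P(A,B)=T^{-1}\big(\langle AB\rangle-\langle A\rangle\langle B\rangle\big), \tag{5}
$$
and $P$ is positive semidefinite. Disorder averages are invariant under translations and under signed permutations of the spin components. In particular, $\mathsf EP(S_i^\alpha,S_j^\gamma)=\delta_{\alpha\gamma}\chi(j-i)$.

Let $X,Y,Z$ generate the rotations which turn axis 2 toward 3, axis 1 toward 2, and axis 1 toward 3, respectively. Then $[X,Y]=Z$, $[Y,Z]=X$ and $[Z,X]=Y$. For a real function $\phi$ on the lattice put
$$
Q(\phi)=\sum_{\langle ij\rangle}(\phi_j-\phi_i)^2+16|K|\sum_i\phi_i^2 .
$$
For antisymmetric matrices $A$ and $B$, Duhamel's formula bounds the first two $s$ derivatives of $e^{A+sB}$ in operator norm by $\|B\|$ and $\|B\|^2$. The exchange energy of the spins $e^{\phi_i(A+sB)}{\bf S}_i$ involves only the matrices $e^{(\phi_j-\phi_i)(A+sB)}$. Hence
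$$
\big|\partial_s^2H_0(e^{\phi(A+sB)}{\bf S})\big|\le Q(\phi)\|B\|^2 . \tag{6}
$$

Let $\partial_{\phi X}$ be the derivative at $\theta=0$ along $\omega\to e^{\theta\phi X}\omega$. Let $\delta_{\phi X}$ be the corresponding derivative along ${\bf S}\to e^{\theta\phi X}{\bf S}$. We define $I_{\phi X}=\delta_{\phi X}H_0$ and the torque
$$
\tau_X(\phi)=\partial_{\phi X}F=\langle I_{\phi X}\rangle .
$$
The torque is linear in $\phi$, and its law is the same for $X$, $Y$ and $Z$. The change of variables in Eq. (4) gives, for any two generators, equal or not,
$$
\partial_{\psi Y}\tau_X(\phi)=\langle\delta_{\psi Y}I_{\phi X}\rangle-P(I_{\phi X},I_{\psi Y}). \tag{7}
$$
Since the law of $\omega$ is invariant, $\mathsf E\,\partial_{\phi X}V=0$ for smooth $V$ of polynomial growth. With Eq. (6), this yields
$$
\mathsf EP(I_{\phi X},I_{\phi X})\le Q(\phi). \tag{8}
$$

Let $\nabla_\mu\phi_i=\phi_{i+\hat\mu}-\phi_i$. For a function $a_{i\mu}$ on the bonds, define the current $j_Z(a)=-\sum_{i,\mu}a_{i\mu}\,{\bf S}_i\cdot Z{\bf S}_{i+\hat\mu}$. Then
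$$
|I_{\phi Z}-j_Z(\nabla\phi)|\le4|K|\sum_i|\phi_i| . \tag{9}
$$
Applying $\delta_{\psi Y}$ to ${\bf S}_i\cdot X{\bf S}_j$ replaces $X$ by $\psi_jXY-\psi_iYX=\psi_iZ+(\psi_j-\psi_i)XY$. Therefore
$$
\big|\delta_{\psi Y}I_{\phi X}-j_Z(\psi\nabla\phi)\big|\le[Q(\phi)Q(\psi)]^{1/2}, \tag{10}
$$
where $(\psi\nabla\phi)_{i\mu}=\psi_i\nabla_\mu\phi_i$. The current in Eq. (10) has no counterpart for $n=2$.

Two elementary estimates will also be needed. For the first, put $f(\theta)=F(e^{\theta\phi X}\omega)$ and $q=Q(\phi)$, so that $f''\le q$. Define
$$
\Gamma_X(\phi)=\int_0^1(q-f'')\,d\theta\ \ge\ f(0)+f'(0)+\tfrac12q-f(1)\ \ge0 .
$$
The function $y=f'-q\theta$ decreases by $\Gamma_X(\phi)$ on $[0,1]$. Thus
$$
\frac{\Gamma_X(\phi)^3}{12}\le\int_0^1y^2(-y')\,d\theta\le2\int_0^1(f'^2+q^2)(q-f'')\,d\theta .
$$
The law of $f'(\theta)$ does not depend on $\theta$, so $\mathsf Ef''=\mathsf Ef'^2f''=0$. We obtain
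$$
\mathsf E\,\Gamma_X(\phi)^3\le24\,q\,\big[q^2+\mathsf E\tau_X(\phi)^2\big]. \tag{11}
$$

For the second, let $D\ge0$ be a smooth convex function on the plane, and let $w>0$. Then $\pm w\,\partial_2D(a,0)\le D(a,\pm w)$. Since $(a,\pm w)$ is the midpoint of $(2a,0)$ and $(0,\pm2w)$,
$$
w\,|\partial_2D(a,0)|\le\tfrac12D(2a,0)+\tfrac12\max_\pm D(0,\pm2w). \tag{12}
$$

## III. RESULTS FOR THE SUSCEPTIBILITY

To prove Eq. (2) we apply rotations at many scales at once, with amplitudes that depend on the disorder. The geometry is arranged so that Eq. (8) remains valid for them.

Fix a residue class modulo 5, and use the scales $\ell=2^k\le L_0$ with $k\ge0$ in that class. For each such $\ell$, place at least $(L_0/\ell)^3$ disjoint cubic cells of side $40\ell$ inside one fixed cube $\Lambda$ of side $80L_0$, centered at the origin. A cell $b$ of scale $\ell$, centered at the site $z$, contains the sets
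$$
B_b=\{|i-z|_\infty\le\ell\},\quad A_b=\{3\ell\le|i-z|_\infty\le6\ell\},\quad \Omega_b=B_b\cup\{8\ell\le|i-z|_\infty\le19\ell\}.
$$
Let $u_b(i)=U((i-z)/\ell)$, where $U$ is a fixed smooth function equal to 1 for $|y|_\infty\le4$ and to 0 for $|y|_\infty\ge5$. Then $\nabla_\mu u_b$ is supported in $A_b$.

For any two cells $b$ and $b'$, equal or not,
$$
\text{at least one of }A_b,\ A_{b'}\text{ is disjoint from }\Omega_b\cup\Omega_{b'} . \tag{13}
$$
This is clear when the scales are equal. If $\ell'\ge32\ell$, the set $A_b\cup\Omega_b$ has diameter at most $38\ell$, while $A_{b'}$ and $\Omega_{b'}$ are at least $64\ell$ apart. So $A_b\cup\Omega_b$ misses either $\Omega_{b'}$ or $A_{b'}$, and each case gives Eq. (13).

Let $\sum^{(\ell)}$ denote the sum over $9\ell\le|{\bf r}|_\infty<18\ell$, and define
$$
c_b=\ell\sum_{i\in B_b}{\sum}^{(\ell)}\chi({\bf r})\,h_i^3h_{i+{\bf r}}^1,\qquad
W_b=\ell\,|B_b|{\sum}^{(\ell)}\chi({\bf r})^2,\qquad W=\sum_bW_b .
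$$
The superscripts on $h$ are spin components. The coefficient $c_b$ depends only on the disorder in $\Omega_b$. Different cells use different ordered pairs of sites, so
$$
\mathsf Ec_bc_{b'}=\delta_{bb'}\,\Delta^2\ell W_b . \tag{14}
$$

Since $u_b=1$ at $i$ and $u_b=0$ at $i+{\bf r}$, the derivative $\partial_{u_bZ}$ changes $h^3_ih^1_{i+{\bf r}}$ into $h^1_ih^1_{i+{\bf r}}$. Two Gaussian integrations by parts give $\mathsf E[Fh_i^1h^1_{i+{\bf r}}]=-\Delta^2\chi({\bf r})$. Hence
$$
\sum_b\mathsf E[c_b\,\tau_Z(u_b)]=-\sum_b\mathsf E[F\,\partial_{u_bZ}c_b]=\Delta^2W . \tag{15}
$$

We now bound the left side of Eq. (15) from above. Put $\Psi=\sum_bc_bu_b$, fix a direction $\mu$, and let $\psi=\nabla_\mu\Psi$. Write $\partial_b$ for $\partial_{(\nabla_\mu u_b)Y}$. These operators commute, because they have the same generator. By Eq. (13), one of $\partial_b$ and $\partial_{b'}$ annihilates $c_bc_{b'}$. Therefore
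$$
\mathsf E[c_bc_{b'}\,\partial_b\partial_{b'}F]=0 .
$$
We apply Eq. (7) to each pair of cells, multiply by $c_bc_{b'}$, sum, and use Eq. (6). The result is
$$
\mathsf EP(I_{\psi Y},I_{\psi Y})\le\mathsf EQ(\psi)\le C\Delta^2W . \tag{16}
$$
The last step uses Eq. (14) and $Q(\nabla_\mu u_b)\le C(\ell^{-1}+|K|\ell)\le C/\ell$.

Next, let $\phi$ equal the coordinate $i_\mu$ on $\Lambda$, and cut it off to zero within a cube of twice the side. This can be done with $Q(\phi)\le CL_0^3$. Since $\partial_bc_b=0$, we have $\mathsf E[c_b\,\partial_b\tau_X(\phi)]=0$, and Eq. (7) gives
$$
\mathsf E\langle\delta_{\psi Y}I_{\phi X}\rangle=\mathsf EP(I_{\phi X},I_{\psi Y}).
$$
We bound the right side by the Cauchy-Schwarz inequality, using Eqs. (8) and (16), and apply Eq. (10) on the left. This yields
$$
|\mathsf E\langle j_Z(\psi\nabla\phi)\rangle|\le CL_0^{3/2}\Delta W^{1/2}. \tag{17}
$$

The bond function $\psi\nabla\phi$ equals $\nabla_\mu\Psi$ on the bonds in direction $\mu$ and vanishes on the others. Summing Eq. (17) over $\mu$ thus bounds $\mathsf E\langle j_Z(\nabla\Psi)\rangle$. By Eq. (9), this differs from the left side of Eq. (15) by at most
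$$
4|K|\,\mathsf E\sum_i|\Psi_i|\le C|K|L_0^{3/2}\big(\Delta^2L_0^4W\big)^{1/2}\le CL_0^{3/2}\Delta W^{1/2}.
$$
Therefore $\Delta^2W\le CL_0^{3/2}\Delta W^{1/2}$, or $W\le CL_0^3/\Delta^2$.

On the other hand, counting cells gives $W\ge L_0^3\sum_\ell\ell\sum^{(\ell)}\chi^2$. Adding the five residue classes bounds the part of Eq. (2) with $|{\bf r}|_\infty\ge9$ by $C/\Delta^2$. For the remaining terms, note that $\mathsf E[h^1_{\bf r}\langle S_0^1\rangle]=\Delta\chi({\bf r})$. Bessel's inequality then gives $\sum_{\bf r}\chi({\bf r})^2\le1/\Delta$, as in Ref. 9. This proves Eq. (2).

We will use it in the following form. Let $\Xi(L)=\sum_{|{\bf r}|_\infty<L}|\chi({\bf r})|$, and let $t_j^2$ be the part of the sum in Eq. (2) with $2^j\le|{\bf r}|_\infty<2^{j+1}$. The Cauchy-Schwarz inequality gives $\Xi(2^k)\le\Delta^{-1/2}+C\sum_{j<k}2^jt_j$. By Young's convolution inequality,
$$
\sum_{L=2^k\le L_0}\big[\Xi(L)/L\big]^2\le C_\Delta . \tag{18}
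$$

## IV. RESULTS FOR THE TORQUE

Equation (18) is not yet enough for Eq. (3), because rare samples with large torques could dominate a mean square. We show here that the torque fluctuates no more than the Imry-Ma twist energy. Let $\Phi$ be smooth and supported in $|y|_\infty\le1$, and let $\phi_i=\Phi((i-z)/L)$ with any center $z$. Then
$$
\|\tau(\phi)\|_2\le C_\Phi L,\qquad1\le L\le L_0 . \tag{19}
$$
This holds for each of the three generators, and the proof does not require $\Delta>0$.

By translation invariance, $\mathsf E|\tau(\phi)|^2=\int|\hat\phi({\bf k})|^2\varrho(d{\bf k})$, where $\varrho$ is a positive measure on the Brillouin zone. The torque on one site is at most $6+4|K|$, so $\varrho$ has total mass at most 100. The quantity
$$
\mathcal A=\sup_{\kappa\ge1/L_0}\kappa^{-4}\varrho(|{\bf k}|\le\kappa)
$$
is finite, and we must bound it by an absolute constant. Poisson summation gives
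$$
|\hat\phi({\bf k})|\le L^3|\hat\Phi(L{\bf k})|+C_\Phi . \tag{20}
$$

Fix a smooth function $u(\rho)$ which equals 1 on $[0,\frac12]$, decreases strictly on $[\frac12,1]$, and vanishes for $\rho\ge1$. Put $u_i=u(|i|/L)$, $q=Q(u)\le CL$, and $t=\|\tau(u)\|_2$. Since $|\hat u({\bf k})|\ge cL^3$ for $|{\bf k}|\le1/L$,
$$
L^4\varrho(|{\bf k}|\le1/L)\le Ct^2/L^2 . \tag{21}
$$

The idea is to compare this torque with one at a much shorter wavelength, by winding the disorder about a second axis. Let $f(a,b)=F(e^{u(aY+bX)}\omega)$. We have $\|aY+bX\|^2=a^2+b^2$, so Eqs. (5) and (6) show that
$$
D(a,b)=f(0,0)+a\tau_Y(u)+b\tau_X(u)+\tfrac12q(a^2+b^2)-f(a,b)
$$
is convex and nonnegative. For $\lambda\ge1$ we have $D(2\lambda,0)\le\Gamma_Y(2\lambda u)$ and $D(0,\pm2)\le\Gamma_X(\pm2u)$. Also,
$$
\partial_be^{u(\lambda Y+bX)}\big|_{b=0}\,e^{-\lambda uY}=\int_0^ue^{s\lambda Y}Xe^{-s\lambda Y}ds=\frac{\sin(\lambda u)X-[1-\cos(\lambda u)]Z}{\lambda}.
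$$
Hence
$$
\partial_bD(\lambda,0)=\tau_X(u)-\lambda^{-1}\big[\tau'_X(\sin\lambda u)-\tau'_Z(1-\cos\lambda u)\big],
$$
where the primed torques are evaluated in the disorder $e^{\lambda uY}\omega$. This disorder has the same law as $\omega$.

By Eq. (12) with $w=1$, and Eq. (11),
$$
\|\partial_bD(\lambda,0)\|_2\le C_\lambda(q+q^{1/3}t^{2/3})\le\tfrac12t+C_\lambda L .
$$
It follows that
$$
t^2\le C\lambda^{-2}\,\mathsf E|\tau(e^{{\rm i}\lambda u}-1)|^2+C_\lambda L^2 . \tag{22}
$$

To estimate the first term, let $\Phi_\lambda(y)=e^{{\rm i}\lambda u(|y|)}-1$ and $E_\lambda(p)=p^2|\hat\Phi_\lambda(p)|/\lambda$. The radial Fourier transform, after one integration by parts, is
$$
\hat\Phi_\lambda(p)=\frac{4\pi}{p^2}\int_0^1\cos(p\rho)\big[\Phi_\lambda+{\rm i}\lambda\rho\,u'e^{{\rm i}\lambda u}\big]d\rho .
$$
Using $s=u(\rho)$ as the variable in the second term gives
$$
E_\lambda(p)\le\frac{8\pi}\lambda+4\pi\Big|\int_0^1\rho(s)\cos[p\rho(s)]\,e^{{\rm i}\lambda s}ds\Big| .
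$$
We average over $\lambda_0\le\lambda\le2\lambda_0$, with $\lambda_0\ge2$, and denote this average by a bar. Plancherel's theorem in the variable $\lambda$ gives $\overline{E_\lambda(p)^2}\le C/\lambda_0$. The third derivatives of $\Phi_\lambda$ are $O(\lambda^3)$, so also $\overline{E_\lambda(p)^2}\le C\lambda_0^4/p^2$.

Now insert Eq. (20) into Eq. (22) and average over $\lambda$. The region $|{\bf k}|\le1/L$ contributes at most $CL^2\mathcal A/\lambda_0^2$, because $|\hat\Phi_\lambda|\le C$. The remaining region contributes at most
$$
CL^2\int_{|{\bf k}|>1/L}\overline{E_\lambda(L|{\bf k}|)^2}\,\frac{\varrho(d{\bf k})}{|{\bf k}|^4}
\le CL^2\mathcal A\sum_{j\ge0}\min\Big\{\frac1{\lambda_0},\frac{\lambda_0^4}{4^j}\Big\}\le CL^2\mathcal A\,\frac{\ln\lambda_0}{\lambda_0}.
$$
The error term in Eq. (20) is absorbed in $C_{\lambda_0}L^2$. We combine this with Eq. (21), take the supremum over $1\le L\le L_0$, and use the bound on the total mass for $\kappa\ge1$. The result is
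$$
\mathcal A\le C\,\frac{\ln\lambda_0}{\lambda_0}\,\mathcal A+C_{\lambda_0}.
$$
A large fixed $\lambda_0$ gives $\mathcal A\le C$. Equation (19) now follows from Eq. (20), on summing over dyadic shells with $|\hat\Phi({\bf p})|\le C_\Phi(1+|{\bf p}|)^{-3}$.

## V. RESULTS FOR THE MAGNETIZATION

In this section the constants may depend on $n$, $\Delta$ and $T_0$. Write $M(v)=\sum_iv_i\langle S_i^1\rangle$, and write $M_L$ when $v$ is the indicator of a cube of side $L$.

Let $R\ge2$ be a power of 2, to be fixed below, and let $L$ be a power of 2 with $R\le L\le L_0$. Divide $\Lambda_L$ into $R^3$ subcubes of side $\ell=L/R$, and sort them into eight classes by the parities of their positions. Let $v$ be the indicator of the union of one class. Then $M(v)=\sum_bM_b$, summed over the $R^3/8$ subcubes in that class.

Choose signs $\epsilon_b=\pm1$. For each subcube with $\epsilon_b=-1$, take a smooth bump of scale $\ell$ which equals $\pi$ on that subcube and vanishes on the others in the class. Let $\phi$ be the sum of these bumps. Then $Q(\phi)\le C_RL$, and Eqs. (11) and (19) give
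$$
\|\Gamma_Y(\phi)\|_3+\|\Gamma_Y(2\phi)\|_3\le C_RL . \tag{23}
$$

Let $f(\theta,s)$ be the free energy obtained by first adding $sv_i$ to $h_i^1$ and then rotating the disorder by $e^{\theta\phi Y}$. In the variables of Eq. (4), the Hamiltonian is linear in $s$ and has no mixed derivative. Thus
$$
D(\theta,s)=f(0,0)+\theta\tau_Y(\phi)-sM(v)+\tfrac12Q(\phi)\theta^2-f(\theta,s)
$$
is convex and nonnegative. At $\theta=1$ the added field has been reversed on the subcubes with $\epsilon_b=-1$. Therefore
$$
\mathcal E:=\partial_sD(1,0)=\sum_b\epsilon_bM_b'-M(v),
$$
where the $M_b'$ are evaluated in the disorder $e^{\phi Y}\omega$ and have the same joint law as the $M_b$. Averaging over the signs with Khintchine's inequality gives, for $p=2$ and $p=5/2$,
$$
\|M(v)\|_p\le CR^{3/2}\|M_\ell\|_p+\max_\epsilon\|\mathcal E\|_p . \tag{24}
$$
We estimate $\mathcal E$ in two ways.

The first estimate gives the Imry-Ma rate, with a moment higher than the second. Let $\xi=(8/\Delta L^3)^{1/2}\sum_iv_ih_i^1$, which is a standard Gaussian variable. With the disorder independent of $\xi$ held fixed, $M(v)$ is a smooth, bounded, nondecreasing function $M(\xi)$.

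Fix $0<\zeta\le1$. Choose $w$ so that the added field $2wv$ shifts $\xi$ by $d=\zeta/(1+|\xi|)$. Equation (12) holds for each sample separately, so $w$ may depend on $\xi$. Monotonicity of $M$ gives $D(0,\pm2w)\le2wV$, where $V=M(\xi+d)-M(\xi-d)$. Hence
$$
|\mathcal E|\le C\zeta^{-1}L^{3/2}(1+|\xi|)\,\Gamma_Y(2\phi)+V . \tag{25}
$$

Take $p=5/2$. We have
$$
V^p\le C\int_{\xi-d}^{\xi+d}|M(y)|^{p-1}\frac{dM}{dy}\,dy .
$$
A given $y$ lies in this range only if $|\xi-y|\le2\zeta/(1+|y|)$. That event has probability at most $C\zeta\gamma(y)(1+y^2)^{-1/2}$, where $\gamma$ is the standard Gaussian density. The derivative of $\gamma(y)(1+y^2)^{-1/2}$ is at most $2\gamma(y)$ in modulus. An integration by parts therefore gives $\mathsf EV^p\le C\zeta\,\mathsf E|M(v)|^p$. Applying Hölder's inequality and Eq. (23) to the first term of Eq. (25), we find
$$
\|\mathcal E\|_{5/2}\le C_R\zeta^{-1}L^{5/2}+C\zeta^{2/5}\|M(v)\|_{5/2}. \tag{26}
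$$

Fix $\zeta$, independent of $R$, so that $C\zeta^{2/5}\le1/2$. Insert Eq. (26) into Eq. (24) and add the eight classes. For $a_p(L)=\|M_L\|_p/L^{5/2}$ this gives
$$
a_{5/2}(L)\le CR^{-1}a_{5/2}(L/R)+C_R .
$$
Now fix $R$ so large that $CR^{-1}\le1/2$, both here and in the corresponding step for $p=2$. For $L<R$ we have trivially $a_p(L)\le R^{1/2}$. Thus $a_{5/2}$ is bounded. Equations (24) and (26) then bound $\|M(v)\|_{5/2}$ by $CL^{5/2}$, and so
$$
\|\mathcal E\|_{5/2}\le CL^{5/2}. \tag{27}
$$

The second estimate brings in the sum rule. Since $\partial_sD(0,0)=0$ and the Hessian of $D$ is positive semidefinite,
$$
|\mathcal E|\le\int_0^1|\partial_\theta\partial_sD|\,d\theta\le\Gamma_Y(\phi)^{1/2}\Big(\int_0^1\partial_s^2D\,d\theta\Big)^{1/2},
$$
with all derivatives taken at $s=0$. Here $\partial_s^2D$ is the susceptibility to the rotated field, in the rotated disorder. Its average is
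$$
\mathsf E\,\partial_s^2D=\sum_{i,j}v_iv_j\cos[\theta(\phi_i-\phi_j)]\,\chi(j-i)\le L^3\,\Xi(L).
$$
Hölder's inequality and Eq. (23) give
$$
\|\mathcal E\|_{3/2}\le\|\Gamma_Y(\phi)\|_3^{1/2}\,[L^3\Xi(L)]^{1/2}\le CL^{5/2}[\Xi(L)/L]^{1/2}. \tag{28}
$$

We interpolate between Eqs. (27) and (28), using $\|\mathcal E\|_2\le\|\mathcal E\|_{3/2}^{3/8}\|\mathcal E\|_{5/2}^{5/8}$. Equation (24) with $p=2$ then becomes
$$
a_2(L)\le\tfrac12a_2(L/R)+C[\Xi(L)/L]^{3/16}.
$$
Take the $\ell^{32/3}$ norm of this inequality over dyadic $L$. By Eq. (18), $\sum_La_2(L)^{32/3}\le C$, and hence $\sum_La_2(L)^{12}\le C$. Finally, restoring the thermal fluctuations gives
$$
Lm_L^2\le n\,a_2(L)^2+nT\,\Xi(L)/L^2\le n\,a_2(L)^2+C/L .
$$
This proves Eq. (3).

## VI. DISCUSSION

Consider any limit of the averaged two-spin correlation function as $N\to\infty$. The temperature may be fixed, or may tend to zero along the sequence. Let $\sigma(\kappa)$ be the weight of the structure factor in $|{\bf k}|\le\kappa$, including any Bragg peak at ${\bf k}=0$. The squared form factor of a cube is bounded below for $|{\bf k}|\le1/L$, and is at most $C(L|{\bf k}|)^{-2}$ everywhere. Therefore
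$$
c\,\sigma(1/L)\le m_L^2\le C\sum_{j\ge0}4^{-j}\sigma(2^j/L).
$$

For $K=0$, Eq. (3) passes to the limit with the sum running over all dyadic $L$. It follows that
$$
\sigma(\kappa)=o(\kappa)\quad(\kappa\to0),\qquad m_L^2=o(1/L)\quad(L\to\infty). \tag{29}
$$
Since $\sum_k1/k$ diverges, Eq. (3) also gives $m_L^2=o[L^{-1}(\ln L)^{-1/6}]$ along a set of dyadic scales of density one.

If $S({\bf k})\sim|{\bf k}|^{-(4-\bar\eta)}$ and $\chi({\bf r})\sim|{\bf r}|^{-(1+\eta)}$ with nonzero amplitudes, Eqs. (29) and (2) require
$$
\bar\eta>2,\qquad\eta>1 .
$$
These inequalities apply at a critical point as well as inside a phase. The values $\bar\eta=1$ and $\bar\eta\approx1.13$ reported in Ref. 3 therefore cannot describe the isotropic model with $\Delta>0$. Neither can $\bar\eta=2$, which the Imry-Ma energy balance permits.

For $0<|K|\le J$, the same argument gives $\sigma(\kappa)\le C\kappa$ for $\kappa\ge(|K|/J)^{1/2}$. A weak cubic anisotropy can thus put a weight of at most $C(|K|/J)^{1/2}$ into wave vectors below this crossover. That bounds a ferromagnetic Bragg peak and a possible QLRO peak together.

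These results fall short of the prediction of Refs. 8 and 10. The gain over the Imry-Ma rate is a factor which tends to zero, and we have not shown that it is a power of $L$. The bounds concern periodic boundary conditions, and do not replace the estimate of Ref. 12 for arbitrary boundary conditions. Equations (2) and (3) need a Gaussian component in the field, although Eq. (19) holds with pinning centers alone. The twelve-state model has no continuous rotations, so its intermediate phase is neither established nor excluded here.

## VII. CONCLUSION

We have shown that the three-dimensional random-field Heisenberg model, and every $O(n)$ model with $n\ge3$, has correlations which decay strictly faster than the Imry-Ma rate. This holds at all temperatures and for arbitrarily weak Gaussian disorder, with or without dilute strong pinning. Two non-commuting rotations of the disorder give a sum rule for the susceptibility and a bound on the torque fluctuations, and together these imply $m_L^2=o(1/L)$. Any power-law correlated phase of the isotropic model must have a structure factor less singular than $|{\bf k}|^{-2}$.
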